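\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{MThm}[Thm]{Main Theorem}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Qu}{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\shc}{\operatorname{sc}}
\newcommand{\ssc}{\operatorname{ssc}}
\newcommand{\EE}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}

\title{Heegaard splittings, the pants complex and volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Johnson showed that the pants distance of a Heegaard splitting, less the genus, converges under stabilization to an invariant of the manifold. We estimate this limit and the genus at which it is reached. For a closed irreducible manifold, the limit agrees with the special shadow complexity up to universal constants. For a closed hyperbolic manifold of volume $V$ with injectivity radius bounded below, it lies between multiples of $V$ and $V\log^3V$. The main step is a proof that a 3--manifold with $t$ tetrahedra bounds a 4--manifold with $O(t\log^3t)$ simplices.
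\end{abstract}

\maketitle

\section{Introduction}

Hempel's distance \cite{He} measures a Heegaard splitting in the curve complex. Johnson \cite{J} made the same measurement in the pants complex and in the dual curve complex. He proved that, once the genus is subtracted, the two distances converge under stabilization to invariants $A^P(M)$ and $A(M)$ of the manifold. His theorem does not say when the limits are reached or how large they are. The first of his closing questions asks whether they are comparable to a known invariant, and suggests hyperbolic volume.

We will show that for a closed irreducible manifold, each limit is attained at a genus which exceeds it by at most three. We will also show that $A^P(M)+1$ is within a universal factor of the special shadow complexity, which answers Johnson's question for $A^P$. If $M$ is closed and hyperbolic, with volume $V$ and injectivity radius at least $\epsilon$, then
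\[
c^{-1}V\le A^P(M)\le c_\epsilon V\log^3(V+2).
\]
The upper bound also holds for $A(M)$ and for the shadow complexity, with no condition on the injectivity radius. No constant depends on the genus. We have not been able to decide whether the logarithmic factor is needed.

Brock \cite{Br} related pants distance to volume, and Brock and Souto (see \cite{So}) did so for Heegaard splittings, with constants depending on the genus. The closest earlier work is that of Costantino and Thurston \cite{CT}. They noted that a path in the pants complex determines a shadow, and bounded the shadow complexity between multiples of $V$ and $V^2$. They also showed that a 3--manifold with $t$ tetrahedra bounds a 4--manifold with $O(t^2)$ simplices. Manin and Weinberger \cite{MW}, building on \cite{CDMW}, lowered the last bound to $O(t^{1+\delta})$ for every $\delta>0$. Gromov \cite{Gr} conjectured a linear bound; see \cite{Li} for a recent account. Here we obtain $O(t\log^3t)$.

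Our filling is built over a product of binary trees. Berdnikov \cite{Be} used similar families of trees to construct small cones of bounded degree. Such a cone does not by itself give a small filling, because the chain it carries can have large multiplicities. We place the manifold at random, so that the multiplicities mostly cancel, and then remove the singularities by induction.

Section \ref{defsect} fixes notation. Section \ref{pressect} compares distances and shadows with a kind of surgery presentation. After some preparation in Section \ref{cellsect}, we construct the filling in Section \ref{fillsect} and turn it into a surgery presentation in Section \ref{cancelsect}. The Main Theorem is proved in Section \ref{stabsect}, and Section \ref{questsect} describes what is left open.

\section{Definitions}\label{defsect}

Manifolds are compact, oriented and piecewise linear. They are connected except in Sections \ref{cellsect} and \ref{fillsect}. Logarithms have base two. The letter $c$ denotes a positive constant which may change from line to line. Constants, and the word \emph{bounded}, depend only on any degree bound or finite list fixed in the statement at hand.

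Let $\Sigma$ be a closed surface of genus $g\ge2$. The vertices of the \emph{dual curve complex} $C^*(\Sigma)$ are the pants decompositions of $\Sigma$, and an edge replaces one of the $3g-3$ loops by another. The \emph{pants complex} $C^P(\Sigma)$ retains the edges for which the two loops meet once in a one-holed torus or twice in a four-holed sphere. It is connected, also for surfaces with boundary \cite{HT}.

Let $(\Sigma,H_1,H_2)$ be a Heegaard splitting of a closed manifold $M$. A pants decomposition \emph{defines} $H_i$ if all its loops bound disks in $H_i$. A \emph{path for $\Sigma$} runs from a vertex defining $H_1$ to one defining $H_2$. Write $D(\Sigma)$ and $D^P(\Sigma)$ for the least lengths of such paths in $C^*$ and $C^P$. If $\Sigma_h$ is the stabilization of genus $h$, put
\[
A_h(\Sigma)=D(\Sigma_h)-h,\qquad A^P_h(\Sigma)=D^P(\Sigma_h)-h.
\]
By the Main Theorem of \cite{J}, these sequences of integers have limits $A(M)\le A^P(M)$ which are independent of $\Sigma$. The following is shown in the proofs of Lemmas 15 and 16 of \cite{J}, by placing the new handles in an annulus around one of the loops.

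\begin{Lem}[Johnson]\label{jlem}
Suppose $\Sigma$ has genus $g$ and has a path of length $m$ in $C^*(\Sigma)$. Then $A_h(\Sigma)\le 2m-g$ for all $h\ge g$. If some loop is never moved along the path, then $A_h(\Sigma)\le m-g$ for all $h\ge g$. The same holds for $C^P$ and $A^P_h$.
\end{Lem}

A \emph{shadow} of $M$ is a locally flat simple polyhedron in a 4--manifold which collapses onto it and has boundary $M$; see Turaev \cite{Tu}. It is \emph{special} if its regions are disks and its singular set is a connected graph with at least one vertex. The \emph{shadow complexity} $\shc(M)$ and the \emph{special shadow complexity} $\ssc(M)$ are the least numbers of vertices in a shadow and in a special shadow. Shadow complexity is also defined for link exteriors. We use two facts from \cite[Section 3]{CT}. First, $\shc$ does not increase under Dehn filling. Second, a hyperbolic manifold has volume at most $2v_8\shc(M)$, where $v_8$ is the volume of the regular ideal octahedron.

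Let $t(M)$ be the least number of tetrahedra in a triangulation of $M$. Let $t_c(M)$ be the least number in a triangulation of the exterior of a possibly empty link in $M$. For a closed hyperbolic manifold of volume $V$, a theorem of J\o rgensen and Thurston (see \cite{KR}) gives
\begin{equation}\label{jt}
t_c(M)\le cV,\qquad t(M)\le c_\epsilon V,
\end{equation}
where the second inequality assumes injectivity radius at least $\epsilon$.

\section{Distance and surgery presentations}\label{pressect}

A \emph{piece} is the complement $B$ of one or more open balls in $S^3$, together with a properly embedded 1--manifold, its \emph{tangle}. Each component of $\partial B$ is identified with the oriented unit sphere, so that the ends of the tangle are standard points on the equator. Two such spheres with the same number of ends can be glued by reflection in the equator.

\begin{Def}
Let $\cL$ be a finite list of pieces. A \emph{presentation} of $M$ over $\cL$ of \emph{size} $s$ consists of a closed manifold $Y$ and a link $J\subset Y$, glued together from $s$ copies of pieces in $\cL$, and a Dehn surgery on $J$ which yields $M$. It is \emph{integral} if every surgery slope meets the meridian at most once.
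\end{Def}

There is no bound on the slopes, or on the number of pieces that a component of $J$ visits.

\begin{Lem}\label{pathlem}
If $M$ has a presentation over $\cL$ of size $s$, then $A(M)\le cs$. If the presentation is integral, then $A^P(M)\le cs$.
\end{Lem}

\begin{proof}
By adding small unknots with trivial surgery, we may assume that $J$ meets each gluing sphere $S$ at least twice. Join the points of $J\cap S$ in order by a standard arc of the equator. For each piece $B$ in the list, choose tunnels with ends on the tangle so that the exterior in $B$ of the tangle, the equatorial arcs and the tunnels is a handlebody. This is possible because any 3--manifold with boundary becomes a handlebody when suitable arcs are drilled out.

Let $\Theta$ be the union of $J$ with all these arcs and tunnels, and let $H_1$ be a regular neighborhood of $\Theta$. Its exterior $H_2$ meets each $S$ in one disk and each piece in a handlebody. Thus $H_2$ is a handlebody and $\Sigma=\partial H_1$ is a Heegaard surface for $Y$. Slide the ends of the arcs slightly along $J$, in a fixed way, to make $\Theta$ trivalent. It has at most $cs$ vertices, all on $J$. The meridians of its edges form a pants decomposition $v$ defining $H_1$.

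If $S$ meets $J$ in $j$ points, then the loop $\Sigma\cap S$ lies in a $2j$--holed sphere bounded by loops of $v$. These subsurfaces have disjoint interiors and come in finitely many models. So a bounded number of moves in each takes $v$ to a decomposition containing all the loops $\Sigma\cap S$. On each surface $\Sigma\cap B$ we now see one of finitely many decompositions. A bounded number of moves takes it to one whose loops bound disks in $H_2\cap B$. Hence $v$ is within $cs$ of a vertex defining $H_2$ in $C^P(\Sigma)$.

Now start again from $v$. If a component of $J$ contains $m$ vertices of $\Theta$, then $m-1$ Whitehead moves along it leave it with one vertex. Each is an edge of $C^P(\Sigma)$ between decompositions defining $H_1$. After at most $cs$ moves, every component of $J$ is the core of a solid torus cut off from $H_1$ by one of the disks. The surgery therefore changes $H_1$ into another handlebody. To define it, we replace the meridian by the surgery slope in each of the corresponding one-holed tori. This takes at most one edge of $C^*(\Sigma)$ for each component, and the edge lies in $C^P(\Sigma)$ if the presentation is integral. Lemma \ref{jlem} completes the proof.
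\end{proof}

The converse uses the decomposition into blocks found in Agol \cite{Ag} and in \cite{CT}.

\begin{Lem}\label{blocklem}
There is a finite list with the following property. If $\Sigma$ is a Heegaard surface of genus $g$ for $M$, then $M$ has an integral presentation over this list of size at most $D^P(\Sigma)+6g$.
\end{Lem}

\begin{proof}
Take a shortest path, and precede it by moving each loop once and back again. Call the result $v_0,\dots,v_m$, and write $M=H_1\cup(\Sigma\times[0,m])\cup H_2$. Whenever a loop belongs to $v_i,\dots,v_j$, with $[i,j]$ maximal, form a \emph{tube} in $\Sigma\times[0,m]$ by multiplying an annulus around the loop by $[i-\frac14,j+\frac14]\cap[0,m]$. The tubes are disjoint and none meets both ends. The pairs of pants at integer levels cut their exterior into one block for each move, and some products, which we absorb into the blocks.

Attach 2--handles to each block along the annuli in which it meets the tubes. For a move in a four-holed sphere the result is $S^3$ minus four balls. For a move in a one-holed torus it is $S^3$ minus two balls. The cocores of the handles form a tangle with three ends on each sphere. A sphere with three marked points has a finite mapping class group, so only finitely many pieces arise. Glue them together and cap off the spheres at levels $0$ and $m$ to obtain $Y$.

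If a tube misses both ends, its 2--handles join up to form a solid torus. The meridian of this solid torus is a longitude of the tube, so an integral surgery restores the tube. If a tube meets an end, its 2--handles join up to form a single 2--handle. In $M$, the union of this tube with the thickened disk that its loop bounds in $H_1$ or $H_2$ is a 2--handle attached along the same annulus. So no surgery is needed, and we erase the corresponding arcs from the tangles. What remains of $H_1$ and $H_2$ corresponds to the capping balls.
\end{proof}

\begin{Lem}\label{shadowlem}
There is a finite list over which every $M$ has an integral presentation of size $\ssc(M)$. Conversely, if $M$ has a presentation over $\cL$ of size $s$, then $\shc(M)\le cs$. If the presentation is integral, then $\ssc(M)\le cs$.
\end{Lem}

\begin{proof}
The vertices, edges and regions of a special shadow thicken to 0--, 1-- and 2--handles. The attaching link meets each 0--handle in the edges of a planar tetrahedral graph, and has three strands on each 1--handle. This proves the first statement.

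For the converse, form the graph whose vertices are the pieces and whose edges are the gluing spheres. Thicken it to an oriented surface $R$ made of one disk for each piece. Then $Y=\partial(R\times D^2)$, with each piece lying over its disk. Choose this identification once for each member of $\cL$, in a standard way on the boundary spheres. We may then assume that $J$ lies in $R\times S^1$ and projects to $R$ with at most $cs$ crossings. Discard the components with trivial surgery.

Cap off $R$ to obtain a closed surface $\widehat R$. Then $Y$ is obtained from $\widehat R\times S^1$ by integral surgery on one fiber over each cap. Tilt these fibers so that they project to small circles, and add them to $J$. Add knots which project to the medial graph of the spine of $R$, each with an integral framing and a 0--framed meridian. These pairs do not affect the surgered manifold. Finally, use finger moves to make the projection connected. It still has at most $cs$ crossings, and it now cuts $\widehat R$ into disks.

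The mapping cylinder of the projection is a shadow of the link exterior, with a vertex at each crossing \cite{Tu,CT}. Hence $\shc(M)\le cs$. If the surgery is integral, adding the cores of the 2--handles gives a special shadow of $M$ with the same vertices.
\end{proof}

\section{Cellulations of bounded degree}\label{cellsect}

\begin{Def}
A \emph{cellulation} $X$ is a regular cell complex whose cells are piecewise linear balls. Its \emph{size} $|X|$ is the number of cells. Its \emph{degree} is the largest number of cells incident to (contained in or containing) a single cell. A \emph{filling} of a closed cellulated manifold is a cellulated manifold having it as oriented boundary, with the given cells.
\end{Def}

Suppose $X$ has bounded degree and a subdivision cuts each cell into boundedly many cells, as the barycentric subdivision does. Then $X\times[0,1]$, with one end subdivided, has bounded degree and size at most $c|X|$. We call a stack of boundedly many such products, each facing either way, a \emph{collar}.

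We will use a standard method of resolving singularities (compare Sullivan \cite{Su}). Let $Q$ be a union of oriented $k$--simplices, $k\le4$, with some facets identified in pairs by orientation reversing linear maps. Assume that each simplex embeds in $Q$, and that $Q$ is a manifold near the union $\partial Q$ of the unpaired facets.

For a face $F$, the star of its barycenter in the second barycentric subdivision is a product $F^\circ\times E_F$. Here $F^\circ$ is the polytope obtained by truncating all proper faces of $F$, and $E_F$ is the cone on the link $\Lambda_F$. If $F'/F$ denotes the face of $F'$ opposite to $F$, then
\begin{equation}\label{res}
Q=\bigcup_F F^\circ\times E_F,\qquad
\Lambda_F=\bigcup_{F'\supsetneq F}(F'/F)^\circ\times E_{F'}.
\end{equation}
For interior faces of codimension zero and one, $E_F$ is a point and an interval.

Proceeding by increasing codimension, we may replace $E_F$, for $F\not\subset\partial Q$, by any filling of the current $\Lambda_F$. When its turn comes, $\Lambda_F$ is a closed oriented manifold, and at the end the first union in \eqref{res} is an oriented manifold. Indeed, each union is built from truncated top-dimensional simplices by successively gluing on products of a polytope with some $E_{F'}$. The gluing is along the product of the polytope with $\Lambda_{F'}$, which is a codimension zero submanifold of the boundary.

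We give these unions the product cells. A point lies in at most $k+1$ of the products, so the degree is bounded in terms of the degrees of the $E_F$. Write $\ell_F$ for the number of $k$--simplices containing $F$.

The next lemma is due to Gromov \cite{Gr}; see \cite[Section 2.1]{MW}. We include a proof based on Kirkpatrick's method of coarsening planar triangulations \cite{Ki}.

\begin{Lem}\label{deglem}
There is a universal constant $L_0$ such that the following hold.
\begin{enumerate}
\item A cellulated circle or 2--sphere of bounded degree and size $n$ is filled by a disk or ball of bounded degree and size at most $cn$.
\item A manifold of dimension two or three, triangulated with $n$ simplices, has a cellulation of degree at most $L_0$ and size at most $cn$. If the manifold is closed and the triangulation has bounded degree, then a collar joins the two.
\end{enumerate}
\end{Lem}

\begin{proof}
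A polygon is filled by a zigzag of diagonals. To prove (2), subdivide so that the triangulation is simplicial and the boundary is a full subcomplex. Use \eqref{res}, omitting the products for $F\subset\partial Q$, which form a product neighborhood of the boundary. Replace the remaining cones by the disks and balls from (1). Each $E_F$ has universally bounded degree and size at most $c\ell_F$, as required.

If the triangulation has bounded degree, consider the cellulation in which each $E_F$ is a single cell. The new cellulation and the second barycentric subdivision both cut its cells into boundedly many cells. This gives the collar. For surfaces, the argument has used only disks.

It remains to fill a sphere. By (2) for surfaces and a barycentric subdivision, a collar joins any triangulated sphere of bounded degree with $m$ vertices to one of universally bounded degree with at most $c_0m$ vertices. Here $c_0$ is universal.

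By the five color theorem, we can choose a fifth of the vertices of a triangulated sphere with no two adjacent. Delete them one at a time and fill the holes with diagonals. When $m$ is large we can keep the triangulation simplicial, since a simple plane graph extends to a maximal one. The old and new triangulations both subdivide the cellulation in which each deleted star is one cell, so a collar joins them.

Repeat this a bounded number of times, until at most $m/(2c_0)$ vertices remain, and then restore the universal degree bound. We have halved the number of vertices using one collar. Continue until the sphere has bounded size and cap it with a 3--cell. The sizes of the collars are bounded by a geometric series.
\end{proof}

\begin{Lem}\label{linklem}
Let $X$ be a connected 3--manifold with $t$ tetrahedra whose boundary is a possibly empty union of tori. Then $X$ is the exterior of a link $K$ in the 1--skeleton of a closed triangulated manifold $M_0$ of bounded degree and size at most $ct$.
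\end{Lem}

\begin{proof}
By Lemma \ref{deglem}, we may assume the triangulation has bounded degree. On each boundary torus, the fundamental cycles of a spanning tree generate the first homology, and any two have connected or empty intersection. So two of them, $\mu$ and $\lambda$, have intersection number $\pm1$. After two barycentric subdivisions, $\mu$ has two disjoint parallel copies. Use Lemma \ref{deglem} to attach disks along them and balls along the two resulting spheres. This attaches a solid torus whose core is isotopic to $\lambda$. Subdivide, and let $K$ be the union of the loops $\lambda$.
\end{proof}

\section{Filling manifolds}\label{fillsect}

Let $M$ be a closed cellulated manifold of dimension $d\in\{2,3\}$, bounded degree and size $n$. Subdivide it barycentrically, and color each vertex by the dimension of its cell. Every $d$--simplex then has one vertex of each color $0,\dots,d$. Put $N=\lceil\log n\rceil$.

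Let $\cC$ be the cone on $M$, regarded as the set of formal sums $\sum t_iv_i$. Here $v_0,\dots,v_d$ span a simplex, $v_i$ has color $i$, each $t_i$ is non-negative, and the \emph{level} $\sum t_i$ is at most $N$. Let $T$ be the infinite rooted binary tree with edges of length one. For $x\in T^{d+1}$, let $t_i$ be the distance of the $i$th coordinate from the root, put $|x|=\sum t_i$, and define
\[
Z=\{x\in T^{d+1}:|x|\le N\}.
\]

The hyperplanes $t_i+t_{i+1}+\dots+t_j\in\mathbb Z$, for $i\le j$, cut $\mathbb R^{d+1}$ into simplices with vertices in $\mathbb Z^{d+1}$. Each simplex lies in a unit cube and between consecutive integer levels. Pulling this triangulation back gives triangulations of $\cC$ and $Z$. They have bounded degree, except near the apex of $\cC$. The part of $\cC$ at a positive integer level $j$ is a subdivision $M_j$ of $M$, of size at most $cnj^d$.

\begin{Lem}\label{randlem}
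There is a union $Q$ of $(d+1)$--simplices as in Section \ref{cellsect}, and a simplicial map $\phi\colon Q\to Z$ which is injective on each simplex, with the following properties. The boundary of $Q$ is $M_N$, and the faces which meet it have the same links as in $\cC$. If $\ell(b)$ is one more than the number of $(d+1)$--simplices of $Q$ whose images contain the vertex $b$ of $Z$, then
\begin{equation}\label{moment}
\sum_b\ell(b)^{1.9}\le cn\log^dn.
\end{equation}
\end{Lem}

\begin{proof}
For each vertex $v$ of $M$, choose a ray $r_v$ from the root of $T$, uniformly and independently at random. Define a simplicial map $\phi\colon\cC\to Z$ by
\[
\phi\Bigl(\sum t_iv_i\Bigr)=\bigl(r_{v_0}(t_0),\dots,r_{v_d}(t_d)\bigr).
\]
Let $z$ be the image of the fundamental chain of the part of $\cC$ with level at most $N-1$. For each $(d+1)$--simplex $\tau$ of $Z$, take $|z(\tau)|$ copies of $\tau$, oriented by the sign of the coefficient $z(\tau)$. Take also the simplices in the outer layer of $\cC$, between levels $N-1$ and $N$, keeping the pairings of facets among them.

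The chain $\partial z$ is the image of $M_{N-1}$. So over each $d$--simplex of $Z$, the unpaired facets not at level $N$ occur equally often with the two orientations. Pair them in any way that reverses orientation, and call the result $Q$. No pairing of a facet that meets level $N$ has changed, so the statements about the boundary hold.

We now estimate $z(\tau)$. The simplex $\tau$ lies in a unique product of $d+1$ edges of $T$. For a vertex $v$ of color $i$, let $X_v$ be $1$ if $r_v$ contains the $i$th of these edges and $0$ otherwise. Its mean $p_i$ depends only on $i$, and $\prod p_i\le2^{-|b|}$ for each vertex $b$ of $\tau$. For a $d$--simplex $\sigma=(v_0,\dots,v_d)$ of $M$, let $\varepsilon_\sigma=\pm1$ compare the order of the colors with the orientation. Up to an overall sign,
\[
z(\tau)=\sum_\sigma\varepsilon_\sigma\prod_{i=0}^dX_{v_i}
=\sum_\sigma\varepsilon_\sigma\prod_{i=0}^d(X_{v_i}-p_i).
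\]
To see the second equality, subtract $p_i$ for one color at a time. The sum does not change, because the simplices of $M$ are paired across their facets missing color $i$, and paired simplices have opposite signs.

Distinct simplices differ in some vertex, so the terms of the last sum are uncorrelated and have mean zero. Therefore
\[
\EE\,z(\tau)^2\le cn\prod p_i\le c\,2^{N-|b|}.
\]

The outer layer contributes to $\ell(b)$ only if $|b|\ge N-1$. Its contribution is at most $cY_b$, where $Y_b$ is the number of vertices of $\cC$ sent to $b$. Such a vertex corresponds to a simplex of $M$ whose colors index the non-root coordinates of $b$, and whose rays pass through those coordinates. Thus $Y_b$ is a sum of at most $cn$ indicator variables of mean $2^{-|b|}\le2/n$. Each is independent of all but boundedly many of the others, so $\EE\,Y_b^2\le c$.

Since $Z$ has bounded degree, we conclude that $\EE\,\ell(b)^2\le c\,2^{N-|b|}$ for all $b$. There are $\binom{j+d}{d}2^j$ vertices with $|b|=j$. By Jensen's inequality,
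\[
\EE\sum_b\ell(b)^{1.9}\le c\sum_{j=0}^N(j+1)^d\,2^j\,2^{0.95(N-j)}\le cN^d2^N.
\]
Some choice of rays therefore satisfies \eqref{moment}.
\end{proof}

Let $Z_1$ be the graph on the vertices of $Z$ in which an edge changes one coordinate along an edge of $T$. Two vertices of a simplex of $Z$ are at distance at most $d+1$ in $Z_1$: first move the appropriate coordinates toward the root, and then move the others away from it.

\begin{Thm}\label{fillthm}
A closed cellulated manifold $M$ of dimension $d\in\{2,3\}$, bounded degree and size $n$ has a filling of bounded degree and size at most $cn\log^dn$.

If $d=3$, then a subdivision of $M$ has a triangulated filling $W$ of bounded degree whose vertices are labeled by vertices of $Z$ as follows. Adjacent vertices have labels at distance at most four in $Z_1$, and the number $w_b$ of vertices labeled $b$ satisfies
\begin{equation}\label{labels}
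\sum_b(1+w_b)^{3/2}\le cn\log^3n.
\end{equation}
Moreover, $\partial W$ is a full subcomplex of $W$.
\end{Thm}

\begin{proof}
We treat $d=2$ first and then $d=3$. Take $Q$ from Lemma \ref{randlem} and apply \eqref{res}. If $F$ meets $\partial Q$, its link is a sphere or ball of bounded size, and we keep $E_F$ as a single cell. For the other faces of codimension two, use the disks of Lemma \ref{deglem}. If $d=3$, each remaining edge $F$ now has as its link a surface of bounded degree and size at most $c\ell_F$. Fill it by the case $d=2$, using at most $c\ell_F^{1.1}$ cells.

In either dimension, only the interior vertices $v$ are left. Each $\Lambda_v$ is a closed $d$--manifold of bounded degree and size at most $c\ell_v^{1.1}$. By Lemma \ref{deglem}, a collar joins it to a cellulation $\Lambda_v'$ of degree at most $L_0$ and size $n_v\le c\ell_v^{1.1}$. Attach these collars.

The barycentric subdivision of the outer boundary is the second barycentric subdivision of $M_N$, so a collar joins the outer boundary to $M_N$. Overlaying $M_j$ and $M_{\lceil j/2\rceil}$ cuts each cell of either into boundedly many cells. So a sequence of collars of total size at most $cnN^d$ leads from $M_N$ back to the original cellulation. Attach these as well.

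We have built a cobordism $W_1$ of bounded degree from $M$ to the disjoint union of the $\Lambda'_v$. Since $\sum_{\phi(v)=b}\ell_v\le\ell(b)$, inequality \eqref{moment} gives
\begin{equation}\label{rec}
|W_1|+\sum_vn_v^{1.1}\le c_1n\log^dn.
\end{equation}

We claim that there are constants $a\ge1$ and $L_1$ with the following property. Every $M$ of degree at most $L_0$ and size $n$ has a filling of size at most $an^{1.1}$ and degree at most $2L_1$, in which each boundary cell is incident to at most $L_1$ cells.

Take $c_1$ for degree $L_0$, and choose $n_0$ so that $c_1n\log^dn<n^{1.1}$ for all $n>n_0$. There are finitely many cellulations of size at most $n_0$. Each has a filling, since closed oriented surfaces and 3--manifolds bound \cite{Ro}. Choose $a$ and $L_1$ to cover these cases, with $L_1$ also bounding the degree of $W_1$.

If $n>n_0$, then \eqref{rec} shows that every $n_v$ is less than $n$. By induction we can fill each $\Lambda'_v$, and the total size is at most
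\[
|W_1|+a\sum_vn_v^{1.1}\le ac_1n\log^dn<an^{1.1}.
\]
A cell of $\Lambda'_v$ is incident to at most $L_1$ cells on each side. A cell of $M$ is incident only to cells of $W_1$. This proves the claim.

Now let $M$ have any bounded degree, and use the claim to fill the $\Lambda'_v$. Then \eqref{rec} gives the first statement of the theorem.

For the second, omit the outer collars, and regard the collar and filling of $\Lambda_v$ together as $E_v$. Assign each cell to one product $F^\circ\times E_F$ containing it, and label it by the image under $\phi$ of a vertex of $F$. Incident cells have labels in a common simplex of $Z$, and at most $c\,\ell(b)^{1.21}$ cells are labeled $b$. Let $W$ be the barycentric subdivision. Since $\frac32\cdot1.21<1.9$, inequality \eqref{labels} follows from \eqref{moment}.
\end{proof}

Together with Lemma \ref{deglem}, this gives the following.

\begin{Coro}
A closed oriented 3--manifold with $t$ tetrahedra bounds an oriented 4--manifold which has a triangulation of bounded degree with at most $ct\log^3(t+1)$ simplices.
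\end{Coro}

\section{Canceling handles}\label{cancelsect}

The dual 2--skeleton of a filling gives a surgery presentation, but of a connected sum of the boundary with copies of $S^1\times S^2$. We will use the labels to remove these summands. The routing in the next lemma is in the style of Kolmogorov and Barzdin \cite{KB}.

\begin{Lem}\label{routelem}
Let $\Gamma$ be the 1--skeleton of the manifold $W$ in Theorem \ref{fillthm}. There is a connected graph $G$ of bounded degree, with at most $cn\log^3n$ vertices, such that the following hold.
\begin{enumerate}
\item There is a spanning tree of $G$ and an ordering of the other edges, such that each lies on a 4--cycle whose remaining edges come earlier or belong to the tree.
\item There is a map $f\colon\Gamma\to G$, injective on vertices and sending edges to edge paths, such that these paths visit each vertex of $G$ a bounded number of times in total.
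\end{enumerate}
\end{Lem}

\begin{proof}
Let $q_b$ be the maximum of $\lceil\sqrt{1+w_{b'}}\rceil$ over the vertices $b'$ within distance four of $b$. Let $m$ be a large integer constant. Define $G$ to be the subgraph of the product graph $Z_1\times\mathbb Z^3$ spanned by the vertices $(b;x,y,z)$ with $0\le x,y,z\le mq_b$. The bound on its size follows from \eqref{labels}.

To prove (1), first build $Z_1\times\{0\}$ in order of increasing $|b|$. At each new vertex, put one downward edge in the tree. Any other downward edge spans a square with it, and the other two sides are already present. Then treat the points $p=(x,y,z)\ne0$ in order of increasing $x+y+z$. Add the vertices $(b;p)$ and the edges which lower a coordinate of $p$ in the same way. An edge from $(b;p)$ to $(b';p)$ then completes a square with the parallel edge one step lower.

To prove (2), send the vertices labeled $b$ to distinct points $(b;x,y,0)$ with $x,y<\lceil\sqrt{1+w_b}\rceil$. Orient each edge of $\Gamma$. If its ends go to $(b;x,y,0)$ and $(b';x',y',0)$, route it along straight segments
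\[
(b;x,y,0)\to(b;x,y,z)\to(b;x',y,z)\to(b;x',y',z)\to(b;x',y',0),
\]
and then along a shortest path from $b$ to $b'$ in $Z_1$. By the choice of $q_b$, the last part stays in $G$.

Among the edges starting over $b$, at most $cq_b$ have a given value of $y$, and at most $cq_b$ have a given value of $x'$. If $m$ is large, we can therefore choose the heights $z$ greedily so that two such edges with the same $y$ or the same $x'$ have different heights. Each horizontal grid line then carries at most one horizontal segment. The other parts of the routes visit $(b;x,y,z)$ only for edges with an end at some $(b'';x,y,0)$, where $b''$ is within distance four of $b$. There are boundedly many such edges.
\end{proof}

\begin{Thm}\label{presthm}
There is a finite list $\cL$ with the following property. If the exterior of a link in a closed manifold $M$ has a triangulation with $t$ tetrahedra, then $M$ has a presentation over $\cL$ of size at most $ct\log^3(t+1)$. If the link is empty, the presentation can be taken to be integral.
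\end{Thm}

\begin{proof}
Take $M_0$ and $K$ from Lemma \ref{linklem}, so that $M$ is obtained by Dehn surgery on $K$. Let $W$ be the labeled filling of $M_0$, with any closed components discarded. Take $\Gamma$, $G$ and $f$ from Lemma \ref{routelem}.

Let $U$ be the regular neighborhood of $M_0\cup\Gamma$ in the second barycentric subdivision of $W$. It consists of $M_0\times[0,1]$, a 0--handle for each interior vertex and a 1--handle for each interior edge. Write $\partial_+U=\partial U\setminus M_0$. The closure of $W\setminus U$ consists of 0--, 1-- and 2--handles dual to the interior simplices of dimensions four, three and two. So $\partial_+U$ has an integral presentation with one piece for each 4--simplex.

Enlarge $U$ by a 0--handle for each vertex of $G$ and a 1--handle for each edge of $G$. For each vertex $u$ of $\Gamma$, add a further 1--handle, called a \emph{rung}, from $u$ to $f(u)$. An edge $e$ of $\Gamma$ now determines a loop $\gamma_e$, made of $e$, $f(e)$ and two rungs. Choose a spanning tree of the 1--skeleton of $M_0$, with root $u_0$. Attach 2--handles, with any framings, along disjoint curves following
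\begin{itemize}
\item the 4--cycles in Lemma \ref{routelem};
\item the loops $\gamma_e$ for the edges $e$ of this spanning tree;
\item the loops $\gamma_e$ for the interior edges $e$ of $\Gamma$.
\end{itemize}
Call the result $U'$. Place a copy of $K$ in $M_0\times\{1\}$, moving it locally so that it misses all the attaching regions.

The handles of $U'$ cancel in pairs, in the following order.
\begin{enumerate}
\item The vertices of $G$ cancel the rung at $u_0$ and the spanning tree of $G$.
\item The other edges of $G$ cancel their 4--cycles, in the given order.
\item Working outward from $u_0$, the rung at each other vertex of $M_0$ cancels $\gamma_e$, where $e$ is the tree edge leading to that vertex.
\item Each interior vertex of $\Gamma$ cancels its rung.
\item Each interior edge $e$ cancels $\gamma_e$.
\end{enumerate}
Each 2--handle runs once over its partner, and otherwise only over $M_0\times\{1\}$ and earlier handles. So the cancellation does not depend on how the curves are knotted or framed, and it remains valid if we first perform the surgery on $K$. Hence that surgery turns $\partial_+U'$ into $M$.

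This describes $M$ by surgery. We have added one piece for each vertex of $G$ and one gluing sphere for each new 1--handle. The new link components are $K$ and the attaching curves, and only $K$ can have non-integral slopes. The size is at most $ct\log^3(t+1)$.

It remains to see that the pieces can be taken from a finite list. In $\partial_+U$, the original surgery solid tori and the parts of the pieces outside them are subcomplexes of bounded size. By Lemma \ref{routelem}, each of them is visited by boundedly many segments of the new curves and feet of rungs. After a bounded subdivision, we may take the curves to be disjoint and simplicial, and the feet to be subcomplexes. Each solid torus then carries one of finitely many configurations. For each configuration, fix an isotopy supported near the solid torus which pushes the curves and feet out of it. In the same way, make the curves transverse to the gluing spheres and move the feet off them. Each old piece now contains one of finitely many tangles. Each new piece has boundedly many boundary spheres and arcs, and we use one fixed tangle for each pattern of connections.
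\end{proof}

\section{Stabilization}\label{stabsect}

The next lemma refines the counting argument in \cite[Lemma 23]{J}. That lemma states that $A(M)\ge2g(M)-2$ for a closed irreducible manifold of Heegaard genus $g(M)$.

\begin{Lem}\label{stablem}
Let $M$ be closed and irreducible, and put $A=A(M)$. Then $A\ge0$, and every Heegaard surface $\Sigma$ of genus $g\ge A+3$ satisfies $D(\Sigma)-g\ge A$. There is a Heegaard surface $\Sigma'$ of genus at most $A+3$ such that $A_g(\Sigma')=A$ for all $g\ge A+3$. The same statements hold for $A^P$ and $D^P$.
\end{Lem}

\begin{proof}
Choose a splitting of large genus $g$ with a path of length $A+g<3g-3$. Some loops are never moved. They bound disks on both sides and so give disjoint spheres, which separate because $M$ is irreducible. Cut the surface along all these loops. Suppose the $i$th component has genus $h_i$, has $k_i\ge1$ boundary loops, and contains $m_i$ of the moves. Each of its interior loops is moved, so
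\[
m_i-h_i\ge2h_i-3+k_i\ge0.
\]
The numbers $m_i-h_i$ have sum $A$. So $A\ge0$, and each of them is at most $A$.

The spheres express $M$ as a connected sum, and one summand is $M$ itself. Let $h$, $k$ and $m$ belong to the corresponding component. Cap each of its boundary loops with a punctured genus one splitting of $S^3$. This gives a Heegaard surface $\Sigma'$ for $M$ whose genus satisfies
\[
2\le h+k\le m-h+3\le A+3.
\]
It has a path of length $m+k$ in which the $k$ boundary loops are never moved. By Lemma \ref{jlem}, $A_g(\Sigma')\le m-h\le A$ for all $g\ge h+k$.

Finally, suppose $\Sigma$ has genus $g\ge A+3$ and $D(\Sigma)<A+g$. Then $D(\Sigma)<3g-3$, so a shortest path leaves some loop unmoved. Lemma \ref{jlem} gives $A\le D(\Sigma)-g<A$, a contradiction. The argument in $C^P$ is the same.
\end{proof}

\begin{MThm}\label{main}
There is a universal constant $c$ such that the following hold for every closed, connected, orientable 3--manifold $M$.
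\begin{enumerate}
\item With $t=t(M)$ and $t_c=t_c(M)$,
\[
A(M)\le c\,t_c\log^3(t_c+1),\qquad A^P(M)\le c\,t\log^3(t+1).
\]
\item Suppose $M$ is irreducible. For each $g\ge A(M)+3$, the limit $A(M)$ is the minimum of $D(\Sigma)-g$ over the Heegaard surfaces of genus $g$. The same holds for $A^P$ and $D^P$. Moreover,
\[
c^{-1}\ssc(M)\le A^P(M)+1\le c\,\ssc(M).
\]
\item Suppose $M$ is hyperbolic with volume $V$. Then
\[
A(M)\le cV\log^3(V+2),\qquad A^P(M)\ge c^{-1}V.
\]
If the injectivity radius is at least $\epsilon$, then also $A^P(M)\le c_\epsilon V\log^3(V+2)$, where $c_\epsilon$ depends only on $\epsilon$.
\end{enumerate}
\end{MThm}

\begin{proof}
Part (1) follows from Theorem \ref{presthm} and Lemma \ref{pathlem}.

The description of the limits in (2) is Lemma \ref{stablem}. Lemmas \ref{shadowlem} and \ref{pathlem} give $A^P(M)\le c\,\ssc(M)$, even when $M$ is reducible. For the reverse inequality, take a surface of genus $g=A^P(M)+3$ with $D^P(\Sigma)=A^P(M)+g$, and apply Lemmas \ref{blocklem} and \ref{shadowlem}.

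The upper bounds in (3) follow from (1) and \eqref{jt}. For the lower bound,
\[
V\le2v_8\shc(M)\le2v_8\ssc(M)\le c\,(A^P(M)+1),
\]
and $A^P(M)\ge2g(M)-2\ge2$.
\end{proof}

The bound on $A(M)$ in (3) is also best possible apart from the logarithms. To see this, fix a closed hyperbolic manifold whose fundamental group maps onto a free group of rank two. For each $m$, it has a cover of degree $m$ whose group maps onto a free group of rank $m+1$. This cover has Heegaard genus at least $m+1$, so its value of $A$ is at least $2m$.

Theorem \ref{presthm}, Lemma \ref{shadowlem} and \eqref{jt} also improve the quadratic bound of \cite{CT}.

\begin{Coro}
A closed hyperbolic 3--manifold of volume $V$ has shadow complexity at most $cV\log^3(V+2)$.
\end{Coro}

We can also say when a given sequence of stabilizations reaches its limit. Johnson's preprint \cite{J2} shows that two splittings of genera $p$ and $q$ of a closed manifold have a common stabilization of genus at most $\frac32p+2q-1$. Applying this to $\Sigma$ and the surface $\Sigma'$ of Lemma \ref{stablem} gives the next corollary. Nothing else in the paper depends on \cite{J2}.

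\begin{Coro}
Let $\Sigma$ be a Heegaard surface of genus $p$ in a closed irreducible manifold $M$. Then $A_g(\Sigma)=A(M)$ for all $g\ge\frac32p+2A(M)+5$. The same holds for $A^P$.
\end{Coro}

\section{Questions and speculations}\label{questsect}

\begin{Qu}
Is $A^P(M)$ bounded by a multiple of $t(M)$?
\end{Qu}

This would remove the logarithms from the estimate of $A^P$ by volume. For irreducible manifolds, Main Theorem \ref{main} makes it equivalent to the same question about special shadows, a form of the problem raised in \cite{CT}. Our construction cannot do better as it stands, since the subdivision $M_N$ already has on the order of $n\log^3n$ simplices.

Johnson asked whether $A^P$ is additive under connected sum. If it is, then the answer to the question above is yes. The reason, which Costantino and Thurston gave for shadow complexity, is that a special spine of $M$ is a special shadow of $M\#\overline M$.

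\begin{Qu}
How much does a short geodesic contribute to $A^P(M)$?
\end{Qu}

The last step in the proof of Lemma \ref{pathlem} replaces a meridian by a surgery slope. This costs one move in $C^*$, but in $C^P$ it costs the distance between the two slopes in the Farey graph. That is why the injectivity radius enters our bound for $A^P$ and not the one for $A$. One might expect a matching lower bound by the sum of these distances over the Margulis tubes, but we have no proof.

\end{document}
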